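\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dd}{\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\bh}{\mathbf h}
\newcommand{\bz}{\mathbf z}
\newcommand{\bg}{\mathbf g}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
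\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1:}}

\begin{document}
\title[Non-radiative gravity water waves]{Non-radiative gravity water waves and unconditional uniqueness of multi-solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two-dimensional gravity water waves over a flat bottom, without surface tension. The first part of the paper is a rigidity theorem. If a solution stays near a sum of nondegenerate solitary waves with distinct speeds, and leaves no energy in a cone slightly wider than the one filled by linear waves, then it converges exponentially fast to a multi-soliton. The second part classifies the solutions that converge to a multi-soliton. If the waves are linearly stable, as all waves of small amplitude are, there is exactly one such solution for each choice of speeds and positions. No rate of convergence is assumed, and the waves may travel in both directions. As in the work of Chen and Jendrej on the Klein--Gordon equation, the decay comes from integrating the equation from $t=+\infty$. Their Strichartz estimates are replaced by a monotonicity formula and by weighted estimates that tolerate a loss of derivatives.
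\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Consider an ideal fluid in irrotational motion in the region $\{-1<y<\eta(t,x)\}$, subject to gravity but not to surface tension. Depth and gravity are normalized to one. Let $v$ be the $x$-derivative of the trace of the velocity potential on the surface. Let $K(\eta)v$ be the trace of the stream function, which solves
\[
\Delta\Psi=0,\qquad \Psi|_{y=-1}=0,\qquad (\Psi_y-\eta_x\Psi_x)|_{y=\eta}=v .
\]
The vertical and horizontal velocities on the surface are
\[
B=\frac{\eta_xv-\partial_x(K(\eta)v)}{1+\eta_x^2},\qquad V=v-B\eta_x .
\]
For $U=(\eta,v)$ the Euler equations take Zakharov's form \cite{Za},
\begin{equation}\label{ww}
\partial_tU=\cF(U):=-\partial_x\cG(U),\qquad
\cG(U):=\Big(K(\eta)v,\ \eta+\tfrac12v^2-\tfrac12(1+\eta_x^2)B^2\Big).
\end{equation}
The energy $\cH(U)=\frac12\int(\eta^2+vK(\eta)v)\,dx$ has $L^2$-gradient $(\cG_2,\cG_1)$, so it is conserved. Linear waves have group velocities in $[-1,1]$.

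A \emph{solitary wave} is a nonzero solution $Q_c(x-ct)$ with $|c|>1$, whose profile is smooth and even, and decays exponentially with all its derivatives. Such waves exist from small amplitude \cite{FH,Be} up to the wave of extreme form \cite{AT,CS}. A \emph{multi-soliton} is a sum
\begin{equation}\label{R}
R(t,x)=\sum_{j=1}^NQ_{c_j}(x-c_jt-x_j),\qquad c_1<\dots<c_N .
\end{equation}
It does not solve \eqref{ww} when $N\ge2$. A solution that approaches $R$ as $t\to\infty$ is called a \emph{pure multi-soliton}. Two questions arise. Are pure multi-solitons the only solutions near $R$ that shed no radiation? Is a pure multi-soliton determined by its speeds and positions? In this paper we answer both, without assuming any decay in time.

\subsection{Related literature}
The second question was settled for the generalized KdV equations by Martel \cite{Ma} and Combet \cite{Co}. For the same equations, Friederich \cite{Fr} showed that non-dispersive solutions near a multi-soliton are multi-solitons, which is the model for our first theorem. Mizumachi \cite{Mi2} proved existence and uniqueness of small $N$-soliton states in FPU lattices. For other equations, uniqueness has often required a rate of convergence; see C\^ote--Friederich \cite{CF} for the Schr\"odinger equation and Martel--Merle \cite{MM2} for the energy-critical wave equation.

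Chen and Jendrej \cite{CJ} removed the rate for the cubic Klein--Gordon equation in three dimensions, and we follow their idea. If there is no radiation at $t=+\infty$, the remainder can be recovered by integrating backward from infinity. If this can be done with constants that are uniform in time, the only source left is the interaction of the solitons, which is exponentially small because the speeds differ. So the convergence is automatically exponential, and the classification can then be carried out in that class.

For water waves, Ming, Rousset and Tzvetkov \cite{MRT} constructed pure multi-solitons of small amplitude under strong surface tension. They do not address uniqueness. They also point out that their coercivity estimate fails without surface tension, where the energy-momentum functional has infinitely many negative directions. In that case Pego and Sun \cite{PS} proved the linear asymptotic stability of one small wave; see Rousset--Sun \cite{RS} for transverse perturbations and Lin \cite{Lin} for the instability of large waves. We know of no earlier uniqueness theorem without a rate for multi-solitons of the water wave system, with or without surface tension.

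The estimates of \cite{CJ} are not available here. The system is quasilinear, and global Strichartz estimates cannot control its quadratic terms in one space dimension. We use instead that solitary waves outrun all radiation. Away from the waves this gives a monotonicity formula in the spirit of Martel--Merle \cite{MM1}. Near each wave it gives decay in the exponentially weighted norms of Pego--Weinstein \cite{PW}. The two tools were combined for lattices by Mizumachi \cite{Mi1}. The work here is to obtain both for a nonlocal equation that loses derivatives, and to run them backward from infinity, one wave at a time.

\subsection{Basic settings}
The symmetry $(\eta,v)(t,x)\mapsto(\eta,-v)(t,-x)$ reverses the direction of travel, so we state the spectral conditions for $c>1$. We assume that each wave belongs to a smooth family: for some $b>0$ and every $k$, the map $c\mapsto e^{b\la x\ra}Q_c\in H^k$ is smooth near the speed in question. In the moving frame, the linearized operator is
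\[
L_c=c\partial_x+\dd\cF(Q_c),\qquad\text{and}\qquad L_c\partial_xQ_c=0,\quad L_c\partial_cQ_c=-\partial_xQ_c .
\]

\begin{defn}\label{def}
For small $a>0$, let $L_c$ act on the functions $h$ with $e^{ax}h\in H^\infty$. The wave $Q_c$ is \emph{nondegenerate} if the generalized eigenvectors with purely imaginary eigenvalues are spanned by $\partial_xQ_c$ and $\partial_cQ_c$. It is \emph{stable} if, in addition, no eigenvalue has positive real part.
\end{defn}

These conditions do not depend on $a$, by Proposition \ref{spec}.

\subsection{Main results}
Below, $s_0$ is a large absolute integer. Our main theorem says that solutions without radiation are multi-solitons.

\begin{thm}\label{main}
Let $Q_{c_1^0},\dots,Q_{c_N^0}$ be nondegenerate solitary waves with $c_1^0<\dots<c_N^0$, and let $1<\sigma<\min_j|c_j^0|$. There exist $\delta,\rho,\beta>0$ with the following property. Let $U\in C([T,\infty);H^{s_0})$ solve \eqref{ww}. Suppose that for every $t\ge T$ there are points $\tilde y_j(t)$ such that
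\begin{equation}\label{near}
\tilde y_{j+1}(t)-\tilde y_j(t)\ge\rho,\qquad
\Big\|U(t)-\sum_jQ_{c_j^0}(\cdot-\tilde y_j(t))\Big\|_{H^{s_0}}\le\delta ,
\end{equation}
and suppose that $U$ is non-radiative, in the sense that
\begin{equation}\label{nonrad}
\liminf_{t\to\infty}\|U(t)\|_{L^2(|x|<\sigma t)}=0 .
\end{equation}
Then there is a multi-soliton \eqref{R}, with $c_j$ close to $c_j^0$, such that
\[
\|U(t)-R(t)\|_{H^{s_0-1}}\le C_Ue^{-\beta t}.
\]
\end{thm}

In particular, every pure multi-soliton converges exponentially, even if nothing is assumed about its trajectories.

\begin{cor}\label{pure}
Let $Q_{c_1},\dots,Q_{c_N}$ be nondegenerate, with $c_1<\dots<c_N$. Let $U$ be a solution bounded in $H^{s_0+1}$ such that
\[
\Big\|U(t)-\sum_jQ_{c_j}(\cdot-y_j(t))\Big\|_{L^2}\to0
\]
for some functions with $y_{j+1}-y_j\to\infty$. Then there are $x_1,\dots,x_N$ such that $\|U(t)-R(t)\|_{H^{s_0-1}}\le C_Ue^{-\beta t}$, where $\beta>0$ depends only on the waves.
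\end{cor}

For stable waves the classification is complete.

\begin{thm}\label{class}
Let $Q_{c_1},\dots,Q_{c_N}$ be stable, with $c_1<\dots<c_N$. There is an integer $s_1$ such that the following holds for all $x_1,\dots,x_N$. Up to the choice of the initial time, there is exactly one solution of \eqref{ww} which is bounded in $H^{s_1}$ for large $t$ and satisfies $\|U(t)-R(t)\|_{L^2}\to0$. For large $t$ it is smooth, and it converges to $R$ exponentially in every $H^k$.
\end{thm}

\begin{cor}\label{small}
There is $c_*>1$ such that the classical small solitary waves with $1<|c|<c_*$ are stable. Hence the three results above apply to any finite collection of them with distinct speeds, of either sign.
\end{cor}

\begin{rem}
The point of these results is the absence of a decay assumption. The existence part of Theorem \ref{class} follows the scheme of \cite{Gr,MRT} and is included to complete the classification. It also shows that $\sigma=1$ is not allowed in Theorem \ref{main}: one could add a very small $(N+1)$-th wave.
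\end{rem}

\begin{rem}
The bounds in $H^s$ are hypotheses, since no global existence theory near solitary waves is available. Theorem \ref{main} allows large and unstable waves, but we verify nondegeneracy only for small ones. We do not treat equal speeds.
\end{rem}

\subsection{Outline of the paper}
Section \ref{s2} contains the estimates on the nonlinearity, the linear theory and the proof of Corollary \ref{small}. Section \ref{s3} proves the monotonicity formula. Theorem \ref{main} and Corollary \ref{pure} are proved in Section \ref{s4}, and Theorem \ref{class} in Section \ref{s5}.

\subsection{Notations}
We write $\|\cdot\|_k$ for the $H^k(\R)$ norm of a function or a pair, and $\|f\|_{k,b}=\|e^{bx}f\|_k$ for the norm of $H^k_b$. We set $X^k_b=H^k_b\times H^{k-1/2}_b$ and $X^k=X^k_0$. Integration by parts gives
\begin{equation}\label{int}
\|f\|_{k,b/2}^2\lesssim\|f\|_{0,b}\|f\|_{2k}.
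\end{equation}
Fr\'echet derivatives are denoted by $\dd$, and $D=-i\partial_x$. We put $\cP(U)=\partial_tU-\cF(U)$. The function $\vartheta$ is smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. The letter $r$ denotes an absolute number of lost derivatives. It may increase finitely many times, and it never depends on $k$.

\section{Preliminaries}\label{s2}
\subsection{Locality of the nonlinearity}
Let $\mathcal U_M=\{U:\|U\|_r\le M,\ 1+\eta\ge1/M\}$, and define the Taylor coefficient
\[
\fa(U)=1+VB_x+\dd B(U)\cF(U).
\]

\begin{lem}\label{loc}
There is $b_0=b_0(M)\in(0,1]$ with the following property. Let $\Phi$ be one of $\cG,\cF,B,V,\fa-1$. Then $\Phi$ is smooth from $H^{k+r}$ to $H^k$, and for $U\in\mathcal U_M$ and $m\ge1$,
\begin{align}
\|\dd^m\Phi(U)[h_1,\dots,h_m]\|_k&\lesssim\sum_i\|h_i\|_{k+r}\prod_{l\ne i}\|h_l\|_r+\|U\|_{k+r}\prod_l\|h_l\|_r,\label{tame}\\
\|e^{\phi_1+\dots+\phi_m}\dd^m\Phi(U)[h_1,\dots,h_m]\|_k&\le C(\|U\|_{k+r})\prod_i\|e^{\phi_i}h_i\|_{k+r}.\label{weight}
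\end{align}
Here the $\phi_i$ are smooth, $\sum_i\|\phi_i'\|_\infty\le b_0$, and the constants depend on bounds for their higher derivatives.
\end{lem}

\begin{proof}
Flatten the fluid domain by $y=-1+(1+\eta(x))y'$, $0<y'<1$. The Dirichlet integral becomes $\int P\nabla\Psi\cdot\nabla\Psi$, where $P$ is a uniformly positive matrix depending smoothly on $(\eta,\eta_x,y')$. Let $\mathcal A$ be the operator of this form on the $H^1$ functions that vanish on the bottom, and let $\tau$ be the trace on the top. Then $K(\eta)=\tau\mathcal A^{-1}\tau^*$. So $K(\eta)$ is symmetric and $\la K(\eta)w,w\ra\simeq\|w\|_{-1/2}^2$.

By Poincar\'e's inequality, $e^\phi\mathcal Ae^{-\phi}$ is still coercive if $\|\phi'\|_\infty\le b_0$. A derivative of $\mathcal A^{-1}$ with respect to $\eta$ is a sum of products of $\mathcal A^{-1}$ and derivatives of $\mathcal A$, and the latter are local operators. Hence, for $m\geq 0$,
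\begin{equation}\label{Kbase}
\|e^{\phi_0+\dots+\phi_m}\dd^mK(\eta)[h_1,\dots,h_m]w\|_{1/2}\lesssim\|e^{\phi_0}w\|_{-1/2}\prod_i\|e^{\phi_i}h_i\|_2 ,
\end{equation}
first for bounded weights and then, by truncation, in general.

Translation invariance gives $\partial_x(K(\eta)w)=K(\eta)w_x+\dd K(\eta)[\eta_x]w$. So $\partial_x^k$ of the expression in \eqref{Kbase} is a sum of terms of the same form, in which the $k$ derivatives are shared among $w$, the $h_i$ and additional arguments equal to $\eta$. This gives \eqref{weight} for $K(\eta)v$, and interpolation gives \eqref{tame}. Both properties are preserved by differentiation, products, smooth pointwise functions and composition.
\end{proof}

From now on, $M$ is fixed in terms of the solitary waves so that all the states below lie in $\mathcal U_M$. Let $a>0$ be small, and let $R_j,R_l$ be solitary waves centered at $y_j,y_l$. Apply \eqref{weight} first with the weights $\pm a(x-y_j)$, $\mp a(x-y_l)$, and then with $2a\la x-y_j\ra$, $-a\la x-y_j\ra$. We get
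\begin{align}
\|\dd^m\Phi(U)[R_j,R_l,h_3,\dots,h_m]\|_k&\lesssim e^{-a|y_j-y_l|}\prod_{i\ge3}\|h_i\|_{k+r},\label{inter}\\
\|e^{a\la x-y_j\ra}\dd^2\Phi(U)[R_j,h]\|_k&\lesssim\|e^{-a\la x-y_j\ra}h\|_{k+r}.\label{pot}
\end{align}

\subsection{Energy estimates}
For $h=(\zeta,\dot v)$, the good unknown is $\bh=\cM_Uh=(\zeta,w)$, where $w=\dot v-(B\zeta)_x$. Lannes's formula for the shape derivative \cite{La} reads $\dd\cG_1(U)h=K(\eta)w+V\zeta$. Differentiating $\cG_2$ gives
\[
\dd\cG_2(U)h=(1+VB_x)\zeta+Vw+B\,\partial_x\dd\cG_1(U)h .
\]
Therefore, along any path $U(t)$,
\begin{equation}\label{good}
\cM_U\big(h_t-\dd\cF(U)h\big)=\cL_U\bh+\big(0,\ \partial_x(\zeta\,\dd B(U)\cP(U))\big),
\end{equation}
where
\[
\cL_U\bh=\big(\zeta_t+\partial_x(V\zeta+K(\eta)w),\ \ w_t+\partial_x(Vw+\fa\zeta)\big).
\]

\begin{lem}\label{energy}
Assume $U(t)\in\mathcal U_M$, $\|U_t\|_r\le M$ and $\fa(U)\ge1/M$. Put
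\[
\cE_k^2=\la\fa\partial_x^k\zeta,\partial_x^k\zeta\ra+\la K(\eta)\partial_x^kw,\partial_x^kw\ra\simeq\|\partial_x^k\bh\|_{X^0}^2 .
\]
There is $C_0=C_0(M)$ such that
\begin{align}
|\dot\cE_0|&\le C_0\big(\cE_0+\|\cL_U\bh\|_{X^0}\big),\label{e0}\\
|\dot\cE_k|&\le C_0(k+1)\cE_k+C_k\big(\|\cL_U\bh\|_{X^k}+(1+\|U\|_{k+r})\|\bh\|_{X^0}\big).\label{ek}
\end{align}
\end{lem}

\begin{proof}
In the derivative of $\cE_0^2$, the terms $\la\fa\zeta,\partial_xKw\ra$ and $\la Kw,\partial_x(\fa\zeta)\ra$ cancel. The terms with $\fa_t$, $\dd K[\eta_t]$ and $\partial_x(V\zeta)$ are $O(\cE_0^2)$. With $\Psi=\mathcal A^{-1}\tau^*w$, the remaining term is
\[
\la Kw,\partial_x(Vw)\ra=-\int P\nabla\Psi\cdot\nabla(V\partial_x\Psi)=O(\|\nabla\Psi\|_{L^2}^2),
\]
by an integration by parts in $x$. This proves \eqref{e0}.

Next, $\cL_U\partial_x^k\bh=\partial_x^k\cL_U\bh-kV_x\partial_x^k\bh+\text{remainders}$. By \eqref{Kbase}, its differentiated version and interpolation, $\dd^mK$ maps $L^2$ to $H^1$. So each remainder is bounded in $X^0$ by $\|U\|_{j+r}\|\bh\|_{X^{k+1/2-j}}$ for some $1\le j\le k$. By interpolation and Young's inequality, this is at most a small multiple of $\cE_k$ plus $C_k(1+\|U\|_{k+r+1})\|\bh\|_{X^0}$. Now apply \eqref{e0} to $\partial_x^k\bh$.
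\end{proof}

The one-sided forms of these estimates survive the addition of a small viscosity. So the Cauchy problem for $\cL_U$ with smooth coefficients is solvable in both time directions.

\subsection{Spectral theory}
We start with the flat surface. There $K(0)=\ell(D)^2$, where $\ell(\xi)=\sqrt{\tanh\xi/\xi}$ is holomorphic and nonzero for $|\operatorname{Im}\xi|<\pi/2$. Put
\[
\omega(\xi)=\xi\ell(\xi),\qquad\cT=\operatorname{diag}(1,\ell(D)),\qquad F_0=\dd\cF(0).
\]
Then $\cT F_0\cT^{-1}=-i\omega(D)\mathsf J$, where $\mathsf J$ exchanges the two components. On $\R$ we have
\[
0<\omega'=\tfrac12\ell\cdot(1+2\xi/\sinh2\xi)\le1 .
\]
By Taylor's formula there is an absolute constant $C_*$ such that
\begin{equation}\label{free}
|\operatorname{Im}\omega(\xi+ib)|\le|b|(1+C_*b^2),\qquad
\|e^{tF_0}\|_{X^k_b\to X^k_b}\lesssim e^{|b|(1+C_*b^2)|t|}\qquad(|b|\le1).
\end{equation}

Now let $Q_c=(\eta,v)$ be a solitary wave with $c>1$, and put $u=c-V$. By \eqref{good}, the operator $A_c=\cM_{Q_c}L_c\cM_{Q_c}^{-1}$ is
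\[
A_c(\zeta,w)=\big(\partial_x(u\zeta-K(\eta)w),\ \partial_x(uw-\fa\zeta)\big),\qquad\fa=1-uB_x .
\]

\begin{lem}\label{wave}
We have $\inf u>0$ and $\inf\fa>0$. The operator $K(\eta)-K(0)$ has a smooth kernel, depending smoothly on $c$. For some $b_1>0$, all derivatives of this kernel are $O(e^{-\frac32|x-x'|-b_1(|x|+|x'|)})$.
\end{lem}

\begin{proof}
Since $K(\eta)v=c\eta$, the harmonic function $y+1-\Psi/c$ equals $0$ on the bottom and $1$ on the surface. Hopf's lemma gives $c-V>0$ and $c-v>0$.

The sign of $\fa$ follows by the standard argument \cite{La}. The pressure $p$ is superharmonic, vanishes on the surface, satisfies $p_y=-1$ on the bottom, and is asymptotic to $-y$. So $p>0$ in the fluid, and Hopf's lemma gives $\fa=-p_y>0$ on the surface.

The function $y+1-\Psi/c$ is the imaginary part of a conformal map onto a strip of height one. On the surface this map is $x\mapsto\alpha(x)$, with $\alpha'=1-v/c$. The boundary value problem defining $K$ is conformally invariant, so, as in \cite{PS},
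\[
K(\eta)w(x)=\int\Gamma(\alpha(x)-\alpha(x'))\,w(x')\,dx',\qquad\Gamma(x)=\frac1\pi\log\coth\frac{\pi|x|}4 .
\]
The logarithmic singularities cancel in $\Gamma(\alpha(x)-\alpha(x'))-\Gamma(x-x')$. The bound follows because $\Gamma$ decays like $e^{-\pi|x|/2}$ and $\alpha'-1$ decays exponentially.
\end{proof}

Call $a\in(0,1]$ \emph{admissible} if $1+C_*a^2<c$. We need the backward flow in $X^0_{-a}$. Since $Q_c$ is even, the reflection $x\mapsto-x$ conjugates $-A_c$ on $X^0_{-a}$ to $A_c$ on $X^0_a$, which is the setting of Definition \ref{def}.

\begin{prop}\label{spec}
Let $a$ be admissible for $c^0>1$. There is $\gamma>0$ such that:
\begin{enumerate}
\item For $c$ near $c^0$ there is a scalar product $(\cdot,\cdot)_c$ on $X^1_{-a}$, equivalent to the usual one and smooth in $c$, with
\begin{equation}\label{garding}
\operatorname{Re}(A_c\bz,\bz)_c\ge\gamma(\bz,\bz)_c-C\|\bz\|_{X^0_{-a}}^2 .
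\end{equation}
\item The operator $A_{c^0}$ generates a group on $X^0_{-a}$, and there is an invariant splitting $X^0_{-a}=E\oplus E'$. The space $E$ is finite-dimensional and is spanned by the generalized eigenvectors with $\operatorname{Re}\mu\le0$, which are smooth. For $\bz\in E'$, $t\ge0$ and every $k\ge0$,
\[
\|e^{-tA_{c^0}}\bz\|_{X^k_{-a}}\lesssim e^{-\gamma t}\|\bz\|_{X^k_{-a}} .
\]
\item The space $E$ is the same for all admissible $a$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $k\in\{0,1\}$ and $m(\xi)=(4+\xi^2)^{k/2}$. Let $\phi$ satisfy $0\le\phi'\in C_c^\infty$. The map
\[
(\zeta,w)\mapsto Z=e^{-ax-\phi}\big(\sqrt\fa\,m(D)\zeta,\ m(D)\ell(D)w\big)
\]
is an isomorphism from $X^k_{-a}$ onto $L^2\times L^2$. By symbolic calculus it transforms $A_c$ into
\[
\tilde A=u(\partial_x+a+\phi')+\operatorname{diag}(q_1,q_2)-i\sqrt\fa\,\omega(D-ia)\mathsf J+\mathcal K .
\]
Here $q_1,q_2$ are real, decay at infinity and do not depend on $\phi$. The operator $\mathcal K$ is compact: it consists of the smoothing term of Lemma \ref{wave} and of commutators whose symbols have order at most $-1/2$ and decay in $x$.

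Since $\sqrt\fa-1$ and $\operatorname{Im}\omega(\xi-ia)$ vanish at infinity, the symmetric part of $\tilde A$ is
\[
u(a+\phi')+\operatorname{diag}(q_1,q_2)-\tfrac12u'+\operatorname{Im}\omega(D-ia)\,\mathsf J+\text{compact}.
\]
This operator is bounded and is continuous in $c$ for the operator norm. Take $c=c^0$ and fix $c'$ with $1+C_*a^2<c'<c^0$. We have $u\ge\inf u>0$, and $u\to c^0$ at infinity. So we can choose $\phi'$ large enough on a compact set that the multiplication part is at least $ac'$ everywhere. By \eqref{free}, for some $\gamma>0$ and some compact self-adjoint $\mathcal K'$,
\begin{equation}\label{g2}
\operatorname{Re}\la\tilde AZ,Z\ra\ge3\gamma\|Z\|_0^2-\la\mathcal K'Z,Z\ra .
\end{equation}

Take $k=1$. Compactness gives $|\la\mathcal K'Z,Z\ra|\le\gamma\|Z\|_0^2+C\|Z\|_{-1}^2$. Together with the continuity in $c$, this proves (1).

Take $k=0$. Up to a bounded operator, $\tilde A$ is the sum of $\frac12(u\partial_x+\partial_xu)$ and a skew-symmetric operator of order $1/2$. Hence it generates a group, and the domain of its $n$-th power is $H^n$. By \eqref{g2}, the semigroup of $-\tilde A-\mathcal K'$ decays exponentially. The semigroup of $-\tilde A$ differs from it by compact operators, so it is quasi-compact. A quasi-compact semigroup has finitely many eigenvalues in the closed right half-plane, each of finite algebraic multiplicity, and it decays exponentially on the complementary spectral subspace \cite[Section V.3]{EN}. After decreasing $\gamma$, this is (2) for $k=0$. For other $k$, commute with powers of $A_{c^0}$.

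For (3), write $A=A_{c^0}$ and $A^0=c^0\partial_x+F_0$, and let $\operatorname{Re}\mu\le0$. By \eqref{free}, the integral $(A^0-\mu)^{-1}=\int_0^\infty e^{-t(A^0-\mu)}dt$ converges in $X^k_{-b}$ for every admissible $b$. By Lemma \ref{wave}, $A-A^0$ maps $H^\infty_{-b}$ to $H^\infty_{-b'}$ whenever $|b-b'|$ is below a fixed constant. A generalized eigenvector satisfies
\[
Y=(A^0-\mu)^{-1}\big((A-\mu)Y-(A-A^0)Y\big).
\]
By induction along its Jordan chain, we move the weight in finitely many steps to any admissible value.
\end{proof}

\begin{proof}[Proof of Corollary \ref{small}]
Put $\epsilon=\sqrt{1-c^{-2}}$. For small $\epsilon$, the waves of \cite{Be} are locally bounded in every $H^k$ with a fixed exponential weight; see \cite[Theorem 1.1]{RS}. They depend smoothly on $\epsilon$ in a Sobolev norm \cite[Theorem 5.1]{PS}. By interpolation they form a smooth family in our sense.

We use the following result \cite[Theorem 3.1]{PS}. Fix $\hat\alpha\in(0,\frac12]$ and put $a=\hat\alpha\epsilon$. If $\epsilon$ is small, then the linearized operator in the variables $(\zeta,\partial_x^{-1}w)\in L^2_a\times H^{1/2}_a$ has no spectrum in the closed right half-plane except $0$, which is an eigenvalue of algebraic multiplicity two.

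Up to a scaling, this operator is $A_c$ on $X^0_a$. Since $c-1\ge\epsilon^2/2$, the weight is admissible if $C_*\hat\alpha^2<\frac12$. By Proposition \ref{spec}(3), $\dim E=2$ for all small weights. So $E$ is spanned by the two neutral modes.
\end{proof}

\subsection{Modulations}
\begin{lem}\label{mod}
Assume \eqref{near}, with $\delta':=\delta+e^{-a\rho}$ small. There are $C^1$ functions $y_j$ such that
\[
|y_j-\tilde y_j|+|\dot y_j-c_j^0|+\Big\|U-\sum_lQ_{c_l^0}(\cdot-y_l)\Big\|_{s_0}\lesssim\delta' .
\]
\end{lem}

\begin{proof}
Require the remainder to be orthogonal in $L^2$ to each $Q'_{c_j^0}(\cdot-y_j)$. The Jacobian of these conditions is within $O(\delta')$ of an invertible diagonal matrix. So they have a unique solution near $\tilde y$, and it is $C^1$ in time. By \eqref{inter}, $U_t=-\sum_lc_l^0Q'_{c_l^0}(\cdot-y_l)+O_{L^2}(\delta')$. Differentiating the conditions gives the bound on $\dot y_j$.
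\end{proof}

\section{Monotonicity of the energy}\label{s3}
In this section we show that a small solution cannot lose energy from a window whose edges move outward faster than linear waves. This bounds the solution at a finite time by its radiation at infinity. The window is not assumed to be bounded in length, and the cubic terms are absorbed rather than integrated in time.

\begin{prop}\label{mono}
Let $\sigma'>1$. For every sufficiently small $a>0$ there is $\delta_2>0$ with the following property. Suppose that $\ep_t=\cF(\ep)+S$ and $\|\ep\|_{s_0}\le\delta_2$ on $[t_0,\infty)$. Let $\xi_\pm(t)$ satisfy $\dot\xi_\pm=\pm\sigma'$, and put
\[
\chi=\big(1+e^{a(x-\xi_+)}+e^{-a(x-\xi_-)}\big)^{-1}.
\]
If $\liminf_{t\to\infty}\|\chi\ep(t)\|_0=0$, then for $k\le s_0/2-2$,
\begin{equation}\label{monoest}
\|\chi\ep(t_0)\|_k\le C\Big(\int_{t_0}^\infty\|\chi S\|_0\,dt\Big)^{1/4},
\end{equation}
with $C$ independent of $t_0$ and $\xi_\pm$.
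\end{prop}

\begin{proof}
The cutoff satisfies
\[
\chi_t=a\sigma'\chi(1-\chi),\qquad|\chi_x|\le a\chi(1-\chi),\qquad|\partial_x^k\chi|\le C_ka^k\chi(1-\chi).
\]
Both $\chi$ and $1-\chi$ change by at most a factor $e^{a|x-x'|}$ between $x$ and $x'$.

We pass to the unknown $z=\cT\ep$. The multipliers $\ell(D)$ and $(4+D^2)^{-1}\ell(D)^{-1}$ have integrable, exponentially decaying kernels. So $\cT$ is bounded in the weighted norms, $\cT^{-1}$ loses at most two derivatives, and Lemma \ref{loc} holds in the new unknown. Let $\tilde\cF$ and $\tilde\cH$ be the vector field and the energy in this unknown. Then
\[
\tilde\cF(z)=-i\omega(D)\mathsf Jz+\cN(z),\qquad\nabla\tilde\cH(z)=z+\cN_1(z),\qquad\tilde\cH(z)\simeq\|z\|_0^2,
\]
where $\cN$ and $\cN_1$ vanish to second order at $0$.

We measure the local energy by the exact energy of the truncated state $\chi z$. Since $\la\nabla\tilde\cH,\tilde\cF\ra=0$,
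\begin{equation}\label{dH}
\frac d{dt}\tilde\cH(\chi z)=\big\la\nabla\tilde\cH(\chi z),\ \Xi_1+\Xi_2+\chi\cT S\big\ra,
\end{equation}
where
\[
\Xi_1=\chi_tz+i[\omega(D),\chi]\mathsf Jz,\qquad\Xi_2=\chi\cN(z)-\cN(\chi z).
\]
Put $\mu=\chi\sqrt{1-\chi}$.

\step{Quadratic terms}
We have $\la\chi z,\chi_tz\ra=a\sigma'\|\mu z\|_0^2$. Let $\check\omega$ be the convolution kernel of $\omega(D)$. The operator $\mu^{-1}\chi[\omega(D),\chi]\mu^{-1}$ has kernel
\[
\check\omega(x-x')\frac{\chi(x)(\chi(x')-\chi(x))}{\mu(x)\mu(x')}
=\check\omega(x-x')\Big(\frac{\chi\chi_x}{\mu^2}(x)\,(x'-x)+O\big(a^2|x-x'|^2e^{Ca|x-x'|}\big)\Big).
\]
The first term has norm at most $a\|\omega'\|_\infty\le a$. The function $\omega''$ is holomorphic and $O(\la\xi\ra^{-3/2})$ for $|\operatorname{Im}\xi|\le\frac32$, so $x^2e^{|x|}\check\omega\in L^1$. Hence the second term has norm $O(a^2)$, and
\begin{equation}\label{quad}
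\la\chi z,\Xi_1\ra\ge a(\sigma'-1-Ca)\|\mu z\|_0^2 .
\end{equation}

\step{Cubic terms}
Put $b=b_0/4$ and $[z]_k(x)=\|e^{-b\la\cdot-x\ra}z\|_k$, and take $a\le b/3$. We apply \eqref{weight} with the weights $-2b\la\cdot-x\ra$, followed by Sobolev's embedding. At each point $x$ we obtain
\[
|\cN(z)|\lesssim[z]_r^2,\qquad|\cN(\chi z)|+|\cN_1(\chi z)|\lesssim\chi^2[z]_r^2,\qquad|\cN(z)-\cN(\chi z)|\lesssim(1-\chi)[z]_r^2 .
\]
The first two bounds give $|\Xi_2|\lesssim\chi[z]_r^2$. Writing $\Xi_2=(\chi-1)\cN(z)+\cN(z)-\cN(\chi z)$ gives $|\Xi_2|\lesssim(1-\chi)[z]_r^2$. Thus $|\Xi_2|\lesssim\chi(1-\chi)[z]_r^2$. In the same way,
\[
|\Xi_1|\lesssim\chi(1-\chi)[z]_r,\qquad|\nabla\tilde\cH(\chi z)|\lesssim\chi[z]_r .
\]
By interpolation, $[z]_r^3\lesssim[z]_0^2\|z\|_{3r}$. Since $\mu$ varies slowly, $\int\mu^2[z]_0^2\,dx\lesssim\|\mu z\|_0^2$. Therefore
\begin{equation}\label{cubic}
|\la\cN_1(\chi z),\Xi_1\ra|+|\la\nabla\tilde\cH(\chi z),\Xi_2\ra|\lesssim\int\mu^2[z]_r^3\,dx\lesssim\delta_2\|\mu z\|_0^2 .
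\end{equation}
The lost derivatives have all been placed on the unweighted factor.

\step{Conclusion}
Choose $a$ small, and then $\delta_2$ small. By \eqref{dH}, \eqref{quad} and \eqref{cubic},
\[
\frac d{dt}\tilde\cH(\chi z)\ge-C\|\chi S\|_0 .
\]
Integrate up to a sequence of times along which $\|\chi\ep\|_0\to0$. This gives $\|\chi z(t_0)\|_0^2\lesssim\int_{t_0}^\infty\|\chi S\|_0\,dt$. Finally, $\|\chi\ep\|_k\lesssim\|\chi z\|_{k+2}\lesssim\|\chi z\|_0^{1/2}\|z\|_{2k+4}^{1/2}$.
\end{proof}

\section{Rigidity of non-radiative solutions}\label{s4}
\subsection{One solitary wave}
We first show that exponential decay in space behind a wave forces exponential convergence in time. The weight $e^{-ax}$ is small ahead of the wave, so faster waves will enter only through the source $f$.

\begin{prop}\label{one}
There is an absolute integer $k_*$ with the following property. Let $Q_{c^0}$ be nondegenerate, with $c^0>1$, and let $a>0$ be small. There are $\delta_*,\beta_*>0$ such that the following holds for $0<\delta_1\le\delta_*$ and $0<\beta\le\beta_*$. Let $y^0$ be continuous, and let $\tilde U\in C^1([T,\infty);H^{k_*}\cap H^{k_*}_{-a})$ satisfy $\cP(\tilde U)=f$, with
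\[
\|\tilde U(t,\cdot+y^0)-Q_{c^0}\|_{k_*}+\|\tilde U(t,\cdot+y^0)-Q_{c^0}\|_{k_*,-a}\le\delta_1,\qquad
\|f(t,\cdot+y^0)\|_{2,-a}\le C_fe^{-\beta t}.
\]
Then there are $c_\infty,x_\infty$ such that, for large $t$,
\[
\|\tilde U(t,\cdot+c_\infty t+x_\infty)-Q_{c_\infty}\|_{0,-a}\le C_{\tilde U}e^{-\beta t},\qquad
|c_\infty-c^0|+|c_\infty t+x_\infty-y^0(t)|\lesssim\delta_1 .
\]
\end{prop}

\begin{proof}
In this proof all $X^k$ norms carry the weight $e^{-ax}$, and $\cM_c=\cM_{Q_c}$. By nondegeneracy, the space $E$ of Proposition \ref{spec} splits as $E_0\oplus E_-$. Here $E_0$ is spanned by the images under $\cM_{c^0}$ of the two neutral modes, and the eigenvalues on $E_-$ have negative real part. Let $\Pi$ be the spectral projection onto $E_0$.

\step{Modulation}
The implicit function theorem gives $C^1$ functions $y,c$, within $O(\delta_1)$ of $y^0,c^0$, such that
\[
z=\tilde U(t,\cdot+y)-Q_c,\qquad\bz=\cM_cz,\qquad\Pi\bz=0 .
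\]
The function $z$ is $O(\delta_1)$ in $H^{k_*}\cap H^{k_*}_{-a}$. With $f$ translated by $y$, we have
\[
\bz_t=A_c\bz+(\dot y-c)\cM_c\partial_xQ_c-\dot c\,\cM_c\partial_cQ_c+\bg_0,
\]
where
\[
\bg_0=\cM_c\big((\dot y-c)z_x+\cN_c(z)+f\big)+\dot c\,(\partial_c\cM_c)z,\qquad
\cN_c(z)=\cF(Q_c+z)-\cF(Q_c)-\dd\cF(Q_c)z .
\]
The nonlinearity loses derivatives, but it is quadratic. By \eqref{weight} and \eqref{int},
\[
\|\cN_c(z)\|_{2,-a}\lesssim\|z\|_{r,-a/2}^2\lesssim\|z\|_{0,-a}\|z\|_{2r}\lesssim\delta_1\|\bz\|_{X^1}.
\]
Hence $\|\bg_0\|_{X^1}\lesssim\delta_1(|\dot y-c|+|\dot c|+\|\bz\|_{X^1})+C_fe^{-\beta t}$.

Now apply $\Pi$ to the equation. We have $\Pi A_{c^0}\bz=0$, and $A_c-A_{c^0}$ is $O(\delta_1)$ from $X^1$ to $X^0$. It follows that
\begin{equation}\label{modeq}
\bz_t=A_c\bz+\bg,\qquad|\dot y-c|+|\dot c|+\|\bg\|_{X^1}\lesssim\delta_1\|\bz\|_{X^1}+C_fe^{-\beta t}.
\end{equation}
Increasing $T$, we may assume $|\dot c|\lesssim\delta_1$.

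\step{Integration from infinity}
By \eqref{garding}, for $\delta_*$ small,
\[
\frac d{dt}(\bz,\bz)_c\ge\gamma(\bz,\bz)_c-C\|\bz\|_{X^0}^2-C\|\bg\|_{X^1}^2 .
\]
Since $\bz$ is bounded in $X^1$, this gives
\begin{equation}\label{high}
\|\bz(t)\|_{X^1}^2\lesssim\int_t^\infty e^{-\gamma(t'-t)}\big(\|\bz(t')\|_{X^0}^2+\|\bg(t')\|_{X^1}^2\big)\,dt' .
\end{equation}
Next we freeze the speed and write $\bz_t=A_{c^0}\bz+\bg+(A_c-A_{c^0})\bz$. We integrate the component in $E'$ from $+\infty$, and the component in $E_-$ from $T$. After decreasing $\gamma$,
\begin{equation}\label{low}
\|\bz(t)\|_{X^0}\lesssim e^{-\gamma(t-T)}+\int_T^\infty e^{-\gamma|t-t'|}\big(\delta_1\|\bz(t')\|_{X^1}+C_fe^{-\beta t'}\big)\,dt' .
\end{equation}
Freezing the speed costs one derivative in \eqref{low}, and \eqref{high} recovers it.

Let $\beta_*=\gamma/4$. For $n\ge T$ and $k=0,1$, put
\[
m_k=\sup_{t\ge T}e^{\beta\min(t,n)}\|\bz(t)\|_{X^k}<\infty .
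\]
By \eqref{modeq}, \eqref{high} and \eqref{low},
\[
m_1\le C(m_0+\delta_1m_1)+C',\qquad m_0\le C\delta_1m_1+C',
\]
where $C$ depends only on the wave and on $a$, and $C'$ does not depend on $n$. For $\delta_*$ small, $m_1$ is therefore bounded uniformly in $n$. So $\|\bz(t)\|_{X^1}=O(e^{-\beta t})$. By \eqref{modeq}, $c(t)$ converges to some $c_\infty$ and $y(t)-c_\infty t$ converges to some $x_\infty$, both at the rate $e^{-\beta t}$. This gives the claim.
\end{proof}

\subsection{Several solitary waves}
\begin{proof}[Proof of Theorem \ref{main}]
Put $\sigma'=(1+\sigma)/2$, and fix $a$ small enough for Proposition \ref{mono}, \eqref{inter} and \eqref{pot}. By a \emph{rate} we mean a positive number depending only on the waves and on $\sigma$. Finitely many rates are chosen below, and $\delta$ and $\rho$ are chosen after all of them. We only consider large $t$.

\step{Setting of the induction}
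Let $y_l$ be given by Lemma \ref{mod}, and put $R_l=Q_{c_l^0}(\cdot-y_l)$. We will replace these functions, one at a time, by exact solitary waves $R_l=Q_{c_l}(\cdot-y_l)$ with $y_l=c_lt+x_l$. At each stage, put $\ep=U-\sum_lR_l$. We call $l$ \emph{settled} if $R_l$ is an exact solitary wave and $\|e^{-a\la x-y_l\ra}\ep\|_0$ decays exponentially at some rate.

At each stage, $\|\ep\|_{s_0}$ and $|\dot y_l-c_l^0|$ will be as small as we wish when $\delta'$ is small. In particular, the $y_l$ separate linearly, and $|\dot y_l|$ exceeds $\sigma$ by a fixed amount. The remainder solves
\[
\ep_t=\cF(\ep)+S,\qquad S=S_0+\sum_{l=1}^NS_l,\qquad S_l=\cF(R_l+\ep)-\cF(\ep)-\partial_tR_l\quad(l\ge1).
\]
Here $S_0$ is a sum of integrals of terms $\dd^2\cF[R_j,R_l]$ with $j\ne l$. By \eqref{inter}, $\|S_0\|_2$ decays exponentially. By \eqref{pot},
\begin{equation}\label{Sl}
\|e^{a\la x-y_l\ra}S_l\|_2\lesssim1,
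\end{equation}
and, by interpolation, the left side decays exponentially if $l$ is settled.

Any cutoff $\chi$ as in Proposition \ref{mono} tends to zero uniformly on $|x|\ge\sigma t$. The $R_l$ tend to zero in $L^2(|x|<\sigma t)$. So \eqref{nonrad} gives $\liminf\|\chi\ep\|_0=0$, and \eqref{monoest} applies.

Let $c_j^0>1$, and suppose that every $l<j$ with $c_l^0>1$ is settled. We show that $j$ can be settled.

\step{Decay behind the wave}
Take $0\le\xi\le y_j(t_0)$, and choose the window with $\xi_-(t_0)=0$ and $\xi_+(t_0)=\xi$. By \eqref{Sl}, for $t\ge t_0$,
\begin{align*}
\|\chi S_l\|_0&\lesssim e^{-a(y_j(t_0)-\xi)}e^{-a(\sigma-\sigma')(t-t_0)}&&\text{if }l\ge j,\\
\|\chi S_l\|_0&\lesssim e^{-a\sigma t_0}e^{-a(\sigma-\sigma')(t-t_0)}&&\text{if }c_l^0<0 .
\end{align*}
All the other sources decay exponentially in $t$. Their constants depend on $U$, but halving their rates removes these constants for large $t$. Moreover $y_j(t_0)\le2c_j^0t_0$ and $\chi(t_0,x)\ge\frac13e^{-a|x-\xi|}$. So \eqref{monoest} yields a rate $\beta'$, and a constant $C$ independent of $U$, such that
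\begin{equation}\label{behind}
\|e^{-a\la x-\xi\ra}\ep(t)\|_k\le Ce^{-\beta'(y_j(t)-\xi)},\qquad0\le\xi\le y_j(t),\quad k\le s_0/2-2 .
\end{equation}
Let $a_j<\min(a,\beta'/2)$ be a small rate. By \eqref{behind}, $\|e^{-2a_j(x-y_j)}\vartheta\ep\|_{k_*}$ is bounded independently of $U$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{smallw}
\|e^{-a_j(x-y_j)}\vartheta\ep\|_{k_*}\lesssim\|\ep\|_{k_*}^{1/2}.
\end{equation}

\step{Isolating the wave}
Put $\tilde U=R_j+\vartheta\ep$ and $\Phi(h)=\cF(R_j+h)-\cF(R_j)$. A direct computation gives
\[
\cP(\tilde U)=\vartheta\Big(S_0+\sum_{l\ge1,\,l\ne j}S_l\Big)+(1-\vartheta)\cP(R_j)+\mathcal C,\qquad\mathcal C=\vartheta\Phi(\ep)-\Phi(\vartheta\ep).
\]
We claim that $\|e^{-a_j(x-y_j)}\cP(\tilde U)\|_2$ decays exponentially if $a_j$ is small enough.

On the support of $\vartheta$ the weight is at most $e^{2a_jc_j^0t}$. The terms $\vartheta S_0$ and $\vartheta S_l$ with $l<j$ decay at rates independent of $a_j$, either because $l$ is settled or because $y_l\le-\sigma t$. For $l>j$, \eqref{Sl} gives the bound $e^{-a_j(y_l-y_j)}$. The term $(1-\vartheta)\cP(R_j)$ is a tail of $(c_j^0-\dot y_j)\partial_xR_j$ at distance at least $\sigma t-1$ from its center. Finally,
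\[
\mathcal C=\vartheta\big(\Phi(\ep)-\Phi(\vartheta\ep)\big)-(1-\vartheta)\Phi(\vartheta\ep).
\]
Apply \eqref{weight} with the weight $ax$ to the first part, and with $-ax$ to the second. Using \eqref{behind} with $\xi=0$, we get
\[
\|e^{a\la x\ra}\mathcal C\|_2\lesssim\|e^{-a\la x\ra}\ep\|_r\lesssim e^{-\beta'y_j}.
\]
This proves the claim.

By \eqref{smallw} and the claim, Proposition \ref{one} applies with the weight $a_j$ and with $y^0=y_j$. Replace $R_j$ by the exact wave that it provides. The new remainder is
\[
(\tilde U-R_j^{\rm new})+(1-\vartheta)\ep ,
\]
so $j$ is settled. The change in $R_j$ is $O(\|\ep\|_{L^\infty_tH^{s_0}}^{1/2})$ in $H^{s_0}$ and is exponentially small near the other waves. So the new remainder is still small, and the indices settled earlier remain settled.

\step{Conclusion}
By induction, all the waves moving to the right are settled. By symmetry, so are those moving to the left. Then $R=\sum R_l$ is a multi-soliton, and $\|S\|_0$ decays exponentially. Apply \eqref{monoest} with $\xi_\pm(t_0)=\pm\xi$ and let $\xi\to\infty$. We find that $\|\ep(t_0)\|_0$ decays exponentially. Interpolation with the bound in $H^{s_0}$ ends the proof.
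\end{proof}

\begin{proof}[Proof of Corollary \ref{pure}]
By interpolation the convergence holds in $H^{s_0}$. So \eqref{near} holds for large $t$, with $c_j^0=c_j$ and with $\delta'$ arbitrarily small. Lemma \ref{mod} gives $y_j(t)/t\to c_j$, which implies \eqref{nonrad}. Theorem \ref{main} provides a multi-soliton, and its profiles must be the $Q_{c_j}$.
\end{proof}

\section{Classification of pure multi-solitons}\label{s5}
In this section the waves are stable, and $R=\sum_jR_j$ is the multi-soliton \eqref{R}. By Corollary \ref{pure}, we may work with solutions that converge exponentially. We prove the two halves of Theorem \ref{class} separately.

Put $W_j=\dd\cF(R_j)-F_0$. By Corollary \ref{pure}, \eqref{inter} and interpolation, there is a rate $\lambda_0>0$ with the following properties. If $U$ is a solution bounded in $H^s$, with $s\ge s_0+1$, and $\|U-R\|_0\to0$, then $\|U-R\|_k\lesssim e^{-2\lambda_0t}$ for $k\le s/2$. Moreover, for every $k$,
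\begin{equation}\label{lin}
\|\cP(R)\|_k\lesssim e^{-\lambda_0t},\qquad\Big\|\Big(\dd\cF(R)-F_0-\sum_jW_j\Big)h\Big\|_k\lesssim e^{-\lambda_0t}\|h\|_{k+r}.
\end{equation}
By Lemma \ref{wave} and \eqref{inter}, $\fa$ is bounded below near $R(t)$ for large $t$. So Lemma \ref{energy} applies there, with $C_0$ depending only on the waves.

Fix a small $a>0$ with $a(2+\max_j|c_j|)<\lambda_0$ and $C_*a^2\le1$. Put $\kappa=\min(\lambda_0,\,a\min_{j\ne l}|c_j-c_l|)$. We write
\begin{align*}
f\in\cO^k(\lambda)&\quad\text{if }\ \|f(t)\|_k=O(e^{-\lambda t}),\\
f\in\cO^k_j(\lambda)&\quad\text{if }\ \|e^{a\la x-c_jt\ra}f(t)\|_k=O(e^{-\lambda t}).
\end{align*}
Let $If(t)=-\int_t^\infty e^{(t-t')F_0}f(t')\,dt'$.

\begin{lem}\label{ops}
Let $\lambda\ge\lambda_0$.
\begin{enumerate}
\item $I$ maps $\cO^{k+r}(\lambda)$ to $\cO^k(\lambda)$, and $\cO_j^{k+r}(\lambda)$ to $\cO_j^k(\lambda)$.
\item $W_j$ maps $\cO^{k+r}(\lambda)$ to $\cO_j^k(\lambda)$, and $\cO_l^{k+r}(\lambda)$ to $\cO_j^k(\lambda+\kappa)$ if $l\ne j$.
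\item For $f\in\cO_j^{k+r}(\lambda)$, the equation $w_t=(F_0+W_j)w+f$ has a solution $J_jf\in\cO_j^k(\lambda)$. It has no other solution in $\cO_j^r(\lambda_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{free} with $b=0$ and $b=\pm a$. Part (2) follows from \eqref{pot}.

For (3), we may assume $c_j>1$ and work in the moving frame. By Proposition \ref{spec} and stability,
\[
\|e^{-tL_{c_j}}h\|_{k,-a}\lesssim(1+t)\|h\|_{k+2,-a}\qquad(t\ge0).
\]
Integration from infinity gives a solution $w$ that is $O(e^{-\lambda t})$ in this one-sided norm, and it is the only one that decays exponentially. By \eqref{pot}, $W_jw+f$ is localized on both sides. The free equation has at most one solution with this decay, so $w=I(W_jw+f)$. Now apply (1).
\end{proof}

\subsection{Uniqueness}
\begin{thm}\label{uniq}
There is $s_1$, depending only on the waves, such that any two solutions $U_1,U_2$ which are bounded in $H^{s_1}$ and satisfy $\|U_i-R\|_0\to0$ coincide for large $t$.
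\end{thm}

\begin{proof}
Put $w=U_1-U_2$. By \eqref{lin},
\[
w_t=\Big(F_0+\sum_jW_j\Big)w+f,\qquad\|f\|_k\lesssim e^{-\lambda_0t}\|w\|_{k+r}\quad(k+r\le s_1/2).
\]

\step{Improving the rate}
We claim that, for an absolute integer $r_1$ and every $\lambda\ge\lambda_0$,
\begin{equation}\label{gain}
w\in\cO^{r_1}(\lambda)\quad\Longrightarrow\quad w\in\cO^0(\lambda+\kappa).
\end{equation}
We omit the upper indices, since only a fixed number of derivatives is lost. Put $w_j=IW_jw\in\cO_j(\lambda)$. Then $w=If+\sum_jw_j$, with $If\in\cO(\lambda+\kappa)$. Moreover
\[
(\partial_t-F_0-W_j)w_j=W_j\Big(If+\sum_{l\ne j}w_l\Big)\in\cO_j(\lambda+\kappa).
\]
By Lemma \ref{ops}(3), $w_j\in\cO_j(\lambda+\kappa)$. This proves \eqref{gain}.

If $w\in\cO^0(\lambda)$, interpolation gives $w\in\cO^{r_1}(\lambda(1-r_1/s_1))$. Let $\Lambda_0$ be any number, and take $s_1\ge2r_1\max(1,\Lambda_0/\kappa)$. We start from $\lambda=2\lambda_0$. Each use of \eqref{gain} increases $\lambda$ by at least $\kappa/2$, as long as $\lambda\le\Lambda_0$. Thus $w\in\cO^0(\Lambda_0)$.

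\step{Vanishing of the difference}
Let $\mathbf w=\cM_{U_2}w$. For large $t$, \eqref{good} and \eqref{tame} give
\[
\|\cL_{U_2}\mathbf w\|_{X^0}\lesssim\|w\|_r^2\lesssim\|w\|_{-1}\|w\|_{2r+1}\lesssim\|\mathbf w\|_{X^0}.
\]
By \eqref{e0}, the energy of $\mathbf w$ satisfies $|\dot\cE_0|\le C_1\cE_0$, where $C_1$ depends only on the waves. On the other hand, $\cE_0\lesssim\|w\|_1\lesssim e^{-\Lambda_0t/2}$. Choosing $\Lambda_0>2C_1$ forces $w=0$.
\end{proof}

\subsection{Existence}
\begin{thm}\label{exist}
There is a solution $U$ of \eqref{ww}, defined for large $t$, with $U-R\in\cO^\infty(\lambda_0/2)$.
\end{thm}

\begin{proof}
\step{Approximate solution}
Let $U_0=R$ and $\lambda_n=\lambda_0+n\kappa$. Suppose that $U_n-R\in\cO^\infty(\lambda_0)$ and $f=-\cP(U_n)\in\cO^\infty(\lambda_n)$. Put
\[
w_n=If+\sum_jJ_jW_jIf,\qquad U_{n+1}=U_n+w_n .
\]
Then $w_n$ and $\partial_tw_n$ belong to $\cO^\infty(\lambda_n)$, and
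\[
\Big(\partial_t-F_0-\sum_lW_l\Big)w_n=f-\sum_{l\ne j}W_lJ_jW_jIf .
\]
By Lemma \ref{ops} and \eqref{lin}, $\cP(U_{n+1})\in\cO^\infty(\lambda_{n+1})$.

Choose $T_n\to\infty$ so fast that $\vartheta(t-T_n)w_n$ and its time derivative are at most $2^{-n}e^{-\lambda_nt/2}$ in $H^n$. Put $U^\flat=R+\sum_n\vartheta(t-T_n)w_n$. Then $U^\flat-R\in\cO^\infty(\lambda_0/2)$, and $\cP(U^\flat)$ decays faster than any exponential in every $H^k$.

\step{Tame estimates}
We remove this error by a Nash--Moser iteration, as Lannes did for the Cauchy problem \cite{La}. We use the simple scheme of \cite{SR}, with norms that couple decay to regularity. Let $\Lambda=2C_0$ and
\[
|g|_k=\sup_{t\ge T}e^{\Lambda kt}\|g(t)\|_k,\qquad\tn g_k=|g|_k+|g_t|_k .
\]
No constant below depends on the large time $T$. These norms satisfy the usual interpolation inequalities. The operators $\Sigma_\theta=1-\vartheta(e^{\Lambda t}\la D\ra/\theta-1)$ satisfy, for $j\ge0$ and $\theta\geq1$,
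\[
\tn{\Sigma_\theta g}_{k+j}\lesssim\theta^j\tn g_k,\qquad\tn{(1-\Sigma_\theta)g}_k\lesssim\theta^{-j}\tn g_{k+j}.
\]

Let $U=U^\flat+g$, with $\tn g_{2r}\le\delta_0$ small. Given $f$, let $\bh$ be the solution of $\cL_U\bh=\cM_Uf$ that vanishes at infinity, obtained as the limit of solutions vanishing at large times. By \eqref{e0}, $\|\bh(t)\|_{X^0}\lesssim e^{-\Lambda jt}|f|_j$ for every $j\ge1$. Insert this in \eqref{ek}. Since $\Lambda(k+1)>C_0(k+1)$, we get
\[
\|\bh(t)\|_{X^k}\lesssim e^{-\Lambda(k+1)t}\big(|f|_{k+1}+|g|_{k+r}|f|_1\big).
\]
Put $h=\cM_U^{-1}\bh$, and estimate $h_t$ from the equation. After increasing $r$ for the last time, \eqref{tame} gives
\begin{equation}\label{nm1}
\tn h_k\lesssim|f|_{k+r}+\tn g_{k+r}|f|_r,\qquad|\cP(U)|_k\lesssim1+\tn g_{k+r}.
\end{equation}
If $f=-\cP(U)$ and $\tn h_r$ is small, then \eqref{good} and Taylor's formula give
\begin{equation}\label{nm2}
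|\cP(U+\Sigma_\theta h)|_0\lesssim|\cP(U)|_r\tn h_r+\tn h_r^2+\tn{(1-\Sigma_\theta)h}_r .
\end{equation}

\step{Iteration}
Let $\theta_0\ge2$ be large and $\theta_{n+1}=\theta_n^{3/2}$. Put $g_0=0$, $p_n=\cP(U^\flat+g_n)$ and $g_{n+1}=g_n+\Sigma_{\theta_n}h_n$, where $h_n$ corresponds to $g=g_n$ and $f=-p_n$. We show by induction that
\[
\tn{g_n}_{2r}\le\delta_0,\qquad|p_n|_0\le\theta_n^{-1}.
\]
For $n=0$ this holds if $T$ is large. Assume it up to $n$. By \eqref{nm1}, for $i<n$,
\[
1+\tn{g_{i+1}}_{k+2r}\le C_k\theta_i^{2r}\big(1+\tn{g_i}_{k+2r}\big).
\]
We have $\prod_{i<n}\theta_i\le\theta_n^2$ and $C_k^n\le C_k'\theta_n$. Hence, for every $k$,
\[
\tn{g_n}_k+|p_n|_k+\tn{h_n}_k\lesssim_k\theta_n^{4r+1}.
\]
The exponent does not depend on $k$, so interpolation gives $|p_n|_k\lesssim_k\theta_n^{-9/10}$ for every $k$. By \eqref{nm1}, $\tn{h_n}_0\lesssim\theta_n^{-9/10}$. Interpolating again, $\tn{h_n}_k\lesssim_k\theta_n^{-4/5}$ for every $k$. Now \eqref{nm2} yields
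\[
|p_{n+1}|_0\le C\theta_n^{-8/5}\le\theta_{n+1}^{-1},\qquad\tn{g_{n+1}}_{2r}\le C\sum_{i\le n}\theta_i^{-4/5}\le\delta_0,
\]
provided that $\theta_0$ is large. This closes the induction. The sequence $g_n$ converges in every norm $\tn\cdot_k$, and its limit $g$ satisfies $\cP(U^\flat+g)=0$.
\end{proof}

Theorem \ref{class} follows from Theorems \ref{uniq} and \ref{exist}.

\end{document}
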